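\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Int}{Int}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\fe}{\mathfrak e}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Turning probes]{Displacing Lagrangian toric fibers by turning probes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide, for every Lagrangian fiber of every closed symplectic toric
four-manifold, whether it is displaceable, and we compute its displacement
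energy. A fiber is displaceable exactly when no bulk deformation of its
potential has a critical point. For these manifolds this confirms an
expectation of Abreu, Borman and McDuff, and removes both restrictions on the
fiber from a recent theorem of Schmitz. The displacing isotopies come from
turning probes: straight lines in an almost toric base that climb from the
boundary to the given point, turn over, and descend again. Such probes also
displace all fibers in the minimal resolutions of cyclic quotient
singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The \emph{displacement energy} $e(X)$ of a compact subset $X$ of a symplectic
manifold $(M,\omega)$ is the infimum of the Hofer norms
$\int_0^1(\max K_t-\min K_t)\,dt$ of the compactly supported Hamiltonians $K$
whose time one map moves $X$ off itself. Thus $X$ is \emph{displaceable} when
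$e(X)<\infty$. We study this number when $M$ is toric, with moment map $\Phi$
and moment polytope $\De$, and $X$ is a Lagrangian fiber $L_u=\Phi^{-1}(u)$,
$u\in\Int\De$. Circles are $\R/\Z$, so that affine lengths in $\De$ are
symplectic areas in $M$.

Obstructions to displacing $L_u$ come from Floer theory. By work of
Fukaya--Oh--Ohta--Ono \cite{FOOO1,FOOO2} and Woodward \cite{W}, a critical
point of an explicit potential function makes $L_u$ nondisplaceable. Following
\cite{ABM}, we then say that $u$ has nonzero \emph{qW invariants}; see
\S\ref{ss:pot}. Constructions have been harder to find. McDuff \cite{Mc}
displaced the fibers that lie less than halfway along a \emph{probe}, a segment
entering $\De$ integrally transversally to a facet; see also \cite{CS}. Abreu,
Borman and McDuff \cite{ABM} lengthened probes by deflecting them, and so
settled the case of Hirzebruch surfaces. They expected all fibers with
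vanishing invariants to be displaceable, but exhibited open sets of such fibers
that their extended probes miss, already in closed four-manifolds.

The strongest general result we know in dimension four is due to Schmitz
\cite[Theorem C]{Sch}. Let $\cH(u)$ be the least affine distance from $u$ to an
edge of $\De$. Using probes in almost toric fibrations, he proved that
$e(L_u)=\cH(u)$ provided that
\begin{itemize}
\item $u$ is off the \emph{caustic}, the graph of points having more than one
closest edge, and
\item $\cH(u)<\frac12\sup\cH$.
\end{itemize}
He reports that the second condition could be removed in each example he
examined \cite[Remark 1.4]{Sch}. The equality $e(L_u)=\cH(u)$ on an open dense
set also appears as a hypothesis in Brendel's work on the classification of
toric fibers \cite[Assumption 4.12]{Br2}. Note that all fibers with nonzero
qW invariants lie on the caustic, so the boundary between displaceable and
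nondisplaceable fibers has to be found there.

\subsection{Main results}

\subsubsection{The classification}

Let $\De\subset\R^2$ be a smooth (that is, Delzant) polygon. For each edge $F$
let $\eta_F$ be its primitive interior conormal, and let
$\ell_F(x)=\ip{\eta_F,x}+\kappa_F$ be the affine distance to $F$. We call
$\cH=\min_F\ell_F$ the \emph{height}. An edge $F$ is \textbf{exposed} at $u$ if
\[
 \eta_F\notin\operatorname{span}_\R
 \{\eta_G : G\ne F,\ \ell_G(u)\le\ell_F(u)\}.
\]
Put $\fe(u)=\min\{\ell_F(u): F\text{ is exposed at }u\}$, with $\fe(u)=\infty$
if no edge is exposed.

\begin{thm}\label{t:main}
Let $(M^4,\omega,\Phi)$ be a closed symplectic toric manifold with moment
polygon $\De$. Then
\[
 e(L_u)=\fe(u)\qquad\text{for every }u\in\Int\De .
\]
Moreover, the following are equivalent:
\begin{itemize}
\item[(i)] $L_u$ is displaceable;
\item[(ii)] the qW invariants of $u$ vanish;
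\item[(iii)] some edge is exposed at $u$;
\item[(iv)] in some almost toric fibration of $M$, the torus $L_u$ is the fiber
over a point less than halfway along a probe.
\end{itemize}
\end{thm}

Lemma~\ref{l:values} makes this explicit. Let $m=\max\cH$. Below height $m$,
the nondisplaceable fibers lie over the finitely many points with three closest
edges, and every other fiber has energy $\cH(u)$. The set $\{\cH=m\}$ is a point
or a segment. Its center is nondisplaceable, and so is each closed half of the
segment whose outer end has four closest edges. A remaining point of the
segment, at affine distance $\xi$ from the nearer end, has energy $m+\xi$.

The method also applies to the noncompact resolutions studied in \cite{ABM}.

\begin{thm}\label{t:res}
In a toric minimal resolution of a cyclic quotient surface singularity, every
Lagrangian toric fiber $L_u$ is displaceable, with $e(L_u)\le\cH(u)$.
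\end{thm}

Here the points off the caustic are covered by \cite[Remark 1.3]{Sch}. The new
case is that of the rays forming the caustic.

\subsubsection{The method of turning probes}

Schmitz trades each vertex of $\De$ for a node and slides the nodes upward,
until $\cH$ is an affine function below a prescribed height. Some nodes get
parked on level curves on the way. A probe can then climb straight up, but its
length is at most $m$, and this accounts for the factor $\frac12$ above.

We stop the nodes just below a height $h\ge\cH(u)$. The level polygon
$\{\cH\ge h\}$ then still has its corners, and a suitable line passing them
changes from climbing at unit speed to descending at unit speed. We call such a
line a \emph{turn}. If both of its legs can be continued downward without
meeting, they form a probe of length about $2h$ or more. The legs wind around
an annulus whose circumference at the bottom can be much smaller than $h$, so
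it is not obvious that they can be kept apart. We achieve this by distributing
the parked nodes between the two gaps that separate the legs. We also use the
parked nodes to steer the first leg through $u$.

The straightening of $\cH$ (Stage 1 in \S\ref{s:proofs}) is Schmitz's canonical
form \cite[\S3.1]{Sch}, and the description of level sets behind it goes back to
Mikhalkin--Shkolnikov \cite{MS}. We reprove the parts we need. Nodal slides were
used to clear the path of a probe by Brendel--Hauber--Schmitz \cite[\S4]{BHS}.
The lower bounds in Theorem~\ref{t:main} follow from known Floer theory. Our
contribution is the construction of turning probes through all the fibers for
which these bounds are finite.

\subsubsection{Examples and scope}

Theorem~\ref{t:main} displaces the points left undecided in the full
resolutions of $\mathbb P(1,3,5)$ and $\mathbb P(1,5,8)$ in \cite[\S4.6]{ABM},
since their qW invariants vanish. Theorem~\ref{t:res} displaces the undecided
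rays and regions of \cite[\S4.5]{ABM}, including those in the resolved $A_n$
singularities. We do not treat orbifolds. In higher dimensions we obtain only
the sufficient condition of Corollary~\ref{c:slice}.

\subsubsection{Organization of the paper}

Section~\ref{s:levels} describes the level sets of $\cH$ and computes $\fe$.
In \S\ref{s:turns} we define turns, state in Theorem~\ref{t:turn} which fibers
they displace, and show that there are enough of them. Theorem~\ref{t:main} is
deduced in \S\ref{s:disp}. The almost toric constructions, which prove
Theorems~\ref{t:turn} and~\ref{t:res}, are collected in \S\ref{s:proofs}.

\section{Level sets of the height}\label{s:levels}

Until \S\ref{ss:res} the polygon $\De$ is compact and smooth. We write
$\De_t=\{\cH\ge t\}$, and all lengths are affine lengths.

\subsection{Moment polygons and their layers}

Suppose that $\De_t$ is a smooth polygon. We name its edges after the
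corresponding edges of $\De$. If $F$ is one of them, with neighbors $F_-$ and
$F_+$, then
\[
 \eta_{F_-}+\eta_{F_+}+(n_F-2)\,\eta_F=0
\]
for an integer $n_F$. (The sphere over $F$ has self-intersection $n_F-2$.) Along
$F$, the function $\ell_{F_\pm}-t$ is the distance to the vertex $F\cap F_\pm$.
Hence the length $|F|_t$ of the edge satisfies the identity
\begin{equation}\label{e:len}
 (\ell_{F_-}-t)+(\ell_{F_+}-t)+(n_F-2)(\ell_F-t)\equiv|F|_t
 \qquad\text{on }\R^2 .
\end{equation}
We use \eqref{e:len} to define $|F|_t$ for all $t\in\R$. It is an affine
function of $t$ with slope $-n_F$.

\begin{lem}\label{l:layers}
There are heights $0=c_0<c_1<\dots<c_N=m$ with the following properties.
\begin{itemize}
\item[(i)] For $c_{i-1}\le t<c_i$, the polygons $\De_t$ are smooth and have the
same set of edges $\mathcal E_i$.
\item[(ii)] Let $c=c_i<m$. The edges $F\in\mathcal E_i$ with $|F|_c=0$ form a
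nonempty set, no two of them are adjacent, and they satisfy
\begin{equation}\label{e:collapse}
 n_F=1,\qquad \ell_F=\ell_{F_-}+\ell_{F_+}-c .
\end{equation}
Deleting them from $\mathcal E_i$ gives $\mathcal E_{i+1}$.
\item[(iii)] For every $i$ and $F\in\mathcal E_i$, the length function computed
in $\mathcal E_i$ satisfies $|F|_0>0$.
\item[(iv)] Let $P_i(t)=\sum_{F\in\mathcal E_i}|F|_t$. If $J$ edges are deleted
at $c=c_i<m$, then
\[
 P_{i+1}(t)=P_i(t)+J(c-t)\qquad\text{and}\qquad P_i(0)>c .
\]
\end{itemize}
\end{lem}

\begin{proof}
Suppose inductively that $\De_{c_{i-1}}$ is smooth with edge set $\mathcal E_i$,
and that the other inequalities $\ell_F\ge t$ are redundant for $t\ge c_{i-1}$.
The normal fan of $\De_t$ stays the same until the first height $c=c_i$ at which
one of the lengths vanishes. If $c=m$ we stop.

Otherwise there is a point with $\cH>c$. If $|F|_c=0$ then $n_F\ge1$, and
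evaluating \eqref{e:len} with $t=c$ at that point gives $n_F<2$. This proves
\eqref{e:collapse}. If adjacent edges $F$ and $G=F_+$ both had length zero, then
adding their two relations would give $\ell_{F_-}+\ell_{G_+}\equiv2c$, which
fails at the same point. By \eqref{e:collapse}, the vectors
$\eta_{F_-},\eta_{F_+}$ form a lattice basis and $\ell_F\ge t$ is redundant for
$t\ge c$. So $\De_c$ is smooth and the induction continues.

If a surviving edge $G$ has $j$ deleted neighbors, then $n_G$ increases by $j$
and $|G|_c$ is unchanged. Its length function therefore becomes
$|G|_t+j(c-t)$, which proves (iii) by induction. A deleted edge has
$|F|_t=c-t$ and two surviving neighbors. This gives the formula for $P_{i+1}$
and, with (iii), the inequality $P_i(0)>c$.
\end{proof}

We call $\{c_{i-1}\le\cH\le c_i\}$ the $i$th \textbf{layer}, and
$c_1,\dots,c_{N-1}$ the \textbf{critical heights}. The symbols $F_\pm$, $n_F$
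and $|F|_t$ always refer to the layer under discussion. An edge deleted at a
critical height $c$ shrinks to a vertex of $\De_c$, called a \textbf{collapse
point}. By \eqref{e:collapse}, such an edge satisfies
\begin{equation}\label{e:far}
 \ell_F>\max(\ell_{F_-},\ell_{F_+})\qquad\text{on }\{\cH>c\}.
\end{equation}

\begin{lem}\label{l:basic}
\begin{itemize}
\item[(i)] In each layer at least three edges have $n_F\ge1$.
\item[(ii)] Every edge $E$ satisfies $\max_\De\ell_E\ge2m$.
\item[(iii)] Suppose $\De_m$ is a segment. Then the last layer has two edges
$E,E^*$ with $\ell_E+\ell_{E^*}\equiv2m$, which converge to $\De_m$. At each end
of $\De_m$ they are joined either by one edge with $n_F=2$, or by two edges with
$n_F=1$. For these joining edges, $\ell_F-m$ restricts on $\De_m$ to the
distance from that end.
\end{itemize}
\end{lem}

We call an end in (iii) \textbf{single} or \textbf{double} accordingly.

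\begin{proof}
(i) The convex hull of the conormals of the layer contains $0$ in its interior,
so it has at least three vertices. If $n_F\le0$, then $\eta_F$ is a convex
combination of $\eta_{F_-}$, $\eta_{F_+}$ and $0$, and is not a vertex.

(ii) Let $F\cap G$ be a vertex of $\De$ at which $\ell_E$ is maximal. By
smoothness $-\eta_E=p\eta_F+p'\eta_G$ with integers $p,p'\ge0$, not both zero.
So $\ell_E+p\ell_F+p'\ell_G\equiv\max_\De\ell_E$. Evaluate this on $\De_m$.

(iii) The functions $\ell_F$ that equal $m$ at an interior point of the segment
are constant along it. Both possible conormals occur, since $\cH$ is maximal
there. This gives $E$ and $E^*$, which belong to the last layer by
\eqref{e:far}. Every other edge of that layer has $|F|_t=n_F(m-t)$ with
$n_F\ge1$. These edges form two chains, one shrinking to each end. Along a
chain $\ell_E$ changes monotonically by $2(m-t)$, so
\[
 \sum_{F\text{ in the chain}}n_F\,|\det(\eta_E,\eta_F)|=2 .
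\]
The terms are positive integers, and the determinant is $1$ for an edge adjacent
to $E$ or $E^*$. The claims follow.
\end{proof}

\subsection{Exposed edges}

\begin{lem}\label{l:values}
Let $u\in\Int\De$ and $a=\cH(u)$.
\begin{itemize}
\item[(i)] If $a<m$, then $\fe(u)=\infty$ when $u$ is a collapse point, and
$\fe(u)=a$ otherwise.
\item[(ii)] If $\De_m=\{u\}$, then $\fe(u)=\infty$.
\item[(iii)] Suppose $u$ lies on a segment $\De_m$, at distance $\xi$ from a
nearest end. If $u$ is not the midpoint and that end is single, then
$\fe(u)=m+\xi$. Otherwise $\fe(u)=\infty$. In either case
$\ell_F(u)\ge m+\xi$ for all $F\ne E,E^*$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Use the layer with $c_{i-1}<a\le c_i$. By \eqref{e:far}, edges deleted
earlier have $\ell_F(u)>a$. So the edges closest to $u$ are those edges of the
layer that contain $u$ at height $a$. If $u$ is not a collapse point, there are
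one or two of them, with independent conormals, and they are exposed. At a
collapse point they are $F_-,F,F_+$. Any two of their conormals span $\R^2$, so
no edge is exposed.

(ii) The closest edges are those of the last layer. Their conormals span $\R^2$
and satisfy the relation $\sum|F|_t\,\eta_F=0$, whose coefficients are positive
for $t<m$ near $m$. So no edge is exposed.

(iii) The edges $E,E^*$ are parallel and closest to $u$, so neither is exposed.
By Lemma~\ref{l:basic}(iii), the least value of $\ell_F(u)$ among the other
edges of the last layer is $m+\xi$. A deleted edge has a neighbor different from
$E$ and $E^*$, because its two neighbors are not parallel. By \eqref{e:far} and
downward induction on the height of deletion, all deleted edges have
$\ell_F(u)>m+\xi$. Thus an exposed edge exists exactly when just one edge other
than $E,E^*$ has $\ell_F(u)=m+\xi$, and then it is that edge.
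\end{proof}

\section{Turning probes}\label{s:turns}

\subsection{The definition and the displaceability method}

\begin{defn}\label{d:turn}
Let $C\subset\R^2$ be an oriented line with primitive integral direction $v$,
and suppose $h:=\max_C\cH>0$. We call $C$ a \textbf{turn at height $h$} if the
following hold for all $t<h$ sufficiently close to $h$.
\begin{itemize}
\item[(a)] $C$ enters $\De_t$ at an interior point of an edge $E$ with
$\ip{\eta_E,v}=1$.
\item[(b)] Each edge $F$ of $\De_t$ that contains the exit point of $C$ has
$\ip{\eta_F,v}=-1$.
\item[(c)] The entry and exit points cut $\partial\De_t$ into two arcs, whose
lengths are given by affine functions $\gamma_1(t),\gamma_2(t)$ with
$\gamma_1(0)>0$ and $\gamma_2(0)>0$.
\end{itemize}
\end{defn}

The values in (c) are extrapolated from heights near $h$. The line $C$ itself
may be far from being a probe in $\De$. Note also that it may exit at a vertex,
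but may not enter at one.

\begin{defn}
Let $C$ be a turn at height $h$, and let $a=\cH(u)<h$. A \textbf{lead-in} from
$u$ to $C$ is a continuous path $\mu\colon[a,h)\to\De$ with $\mu(a)=u$ such that
\begin{itemize}
\item $\mu(t)$ is an interior point of an edge of $\De_t$ for every $t$;
\item in each layer $\mu$ is affine, with integral velocity;
\item for $t$ near $h$, $\mu(t)$ is the point at which $C$ enters $\De_t$.
\end{itemize}
\end{defn}

\begin{thm}\label{t:turn}
Let $C$ be a turn at height $h$ in the moment polygon of a closed toric
four-manifold, and let $u\in\Int\De$.
\begin{itemize}
\item[(i)] If $u$ lies on the segment $C\cap\De_h$ at distance $\xi$ from its
first point, and $\xi$ is less than half the length of this segment, then
$e(L_u)\le h+\xi$.
\item[(ii)] If there is a lead-in from $u$ to $C$, then $e(L_u)\le\cH(u)$.
\end{itemize}
In both cases $L_u$ is the fiber of an almost toric fibration over a point less
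than halfway along a probe.
\end{thm}

The proof is in \S\ref{s:proofs}. The rest of this section is plane geometry.

\subsection{Three kinds of turns}

Fix $h$ and the layer with $c_{i-1}<h\le c_i$. An edge $F$ of this layer is
\textbf{short at $h$} if $n_F=1$ and $|F|_h=0$; then $|F|_t=h-t$. Every other
edge satisfies $|F|_t\ge2(h-t)$ for $t<h$ near $h$, with equality only when
$n_F=2$ and $|F|_h=0$. Every edge of the layer satisfies
\begin{equation}\label{e:bottom}
 |F|_0=|F|_h+n_Fh\ge n_Fh\qquad\text{and}\qquad|F|_0>0 .
\end{equation}

\begin{lem}\label{l:turns}
The following lines, oriented so that $\ell_E$ increases, are turns at
height~$h$.
\begin{itemize}
\item[(i)] The line $\{\ell_G=h\}$, where $G$ and $E$ are adjacent edges and $E$
is not short at $h$.
\item[(ii)] The line $\{\ell_E+\ell_G=2h\}$, where $G$ and $E$ are adjacent
edges, $n_E\ge3$, and $G$ is not short at $h$.
\item[(iii)] When $h=m$ and $\De_m$ is a segment, any line through an interior
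point of $\De_m$ with integral direction $v$ such that $\ip{\eta_E,v}=1$. Here
$E$ is either of the two edges converging to $\De_m$.
\end{itemize}
\end{lem}

\begin{proof}
In each case the line meets $\De_h$ and $\cH\le h$ on it. Let $t<h$ be close to
$h$.

(i) Let $E'$ be the other neighbor of $G$. Then $\ip{\eta_E,v}=1$,
$\ip{\eta_G,v}=0$ and $\ip{\eta_{E'},v}=-1$. The line meets the edges $E$ and
$E'$ of $\De_t$ at distance $h-t$ from their vertices on $G$. The entry point is
interior to $E$, since $E$ is not short. The exit point is interior to $E'$
unless $E'$ is short. In that case it is a vertex, and the next conormal
$\eta_{E'}-\eta_G$ also takes the value $-1$ on $v$. The arc containing $G$ has
length $\gamma_1(t)=|G|_t+2(h-t)$. So $\gamma_1(0)>0$ and
\[
 \gamma_2(0)=\sum_{F\ne G}|F|_0-2h .
\]
By Lemma~\ref{l:basic}(i) and \eqref{e:bottom}, two terms of the sum are at
least $h$. If there is a third term, it is positive. If not, the polygon is a
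triangle, all $n_F$ equal $3$, and both terms are at least $3h$. Hence
$\gamma_2(0)>0$.

(ii) Here $\ip{\eta_E,v}=1$ and $\ip{\eta_G,v}=-1$. The line meets the edges $E$
and $G$ of $\De_t$ at distance $2(h-t)$ from their common vertex. The entry
point is interior because $|E|_t\ge3(h-t)$. The exit point is interior to $G$
unless $n_G=2$ and $|G|_h=0$. In that case it is a vertex, and the next conormal
is $-\eta_E$, as (b) requires. We have $\gamma_1(t)=4(h-t)$. By
Lemma~\ref{l:basic}(i) and \eqref{e:bottom}, $P_i(0)\ge3h+h+h$, so
$\gamma_2(0)\ge h$.

(iii) Let $x$ be the given point of $\De_m$. The line enters $\De_t$ at
$x-(m-t)v$ and exits at $x+(m-t)v$, which are interior points of $E$ and $E^*$.
Consider an end of $\De_m$, at distance $\xi>0$ from $x$. Let $G$ and $G^*$ be
the neighbors of $E$ and $E^*$ at this end. Then $\eta_{G^*}-\eta_G$ is $0$ if
the end is single and $-\eta_E$ if it is double. The arc around this end has
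length
\begin{multline*}
 \bigl(\ell_G(x-(m-t)v)-t\bigr)+2(m-t)+\bigl(\ell_{G^*}(x+(m-t)v)-t\bigr)\\
 =2\xi+\bigl(4+\ip{\eta_{G^*}-\eta_G,v}\bigr)(m-t).
\end{multline*}
The coefficient of $m-t$ is $4$ or $3$, so the value at $t=0$ is positive.
\end{proof}

\subsection{Reaching a turn}

\begin{prop}\label{p:lead}
Suppose that $a=\cH(u)\in(0,m)$ and that $u$ is an interior point of an edge $E$
of $\De_a$. Then there is a lead-in from $u$ to a turn.
\end{prop}

\begin{proof}
We build the path one layer at a time, always staying in the interior of $E$.
Suppose it has reached an interior point $z$ of the edge $E$ of $\De_{t_0}$,
where $t_0>0$ and $c_{i-1}\le t_0<c:=c_i$. In the $i$th layer let $L,R$ be the
neighbors of $E$, and put
\[
 d=c-t_0,\quad n=n_E,\quad w=|E|_c,\quad
 s_L=\ell_L(z)-t_0,\quad s_R=\ell_R(z)-t_0 .
\]
Name the neighbors so that $0<s_L\le s_R$. We have $s_L+s_R=w+nd$. For $r\in\Z$
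let $v_r$ be the integral vector with $\ip{\eta_E,v_r}=1$ and
$\ip{\eta_L,v_r}=1-r$. At the point $z+\tau v_r$,
\begin{equation}\label{e:aim}
 \ell_E=t_0+\tau,\qquad \ell_L-\ell_E=s_L-r\tau,\qquad
 \ell_R-\ell_E=s_R-(n-r)\tau .
\end{equation}

Say that $r$ \emph{lands} if $s_L>rd$ and $s_R>(n-r)d$. The segment in direction
$v_r$ then stays in the interior of $E$ up to and including height $c$. If
$c<m$, we add it to the path and pass to the next layer. If $c=m$, it lies on a
turn of type (iii) in Lemma~\ref{l:turns}, and we are done. The condition for
landing can be written as $0<s_L-rd<w$, so some $r$ lands whenever $w>d$.

Now suppose that $r\in\{1,2\}$ and $s_L\le rd$, and put $h=t_0+s_L/r\le c$. At
height $h$ the last two functions in \eqref{e:aim} equal $0$ and $|E|_h\ge0$.
Hence both are positive at all heights in $[t_0,h)$. The line $z+\R v_r$ is
$\{\ell_L=h\}$ if $r=1$, and $\{\ell_E+\ell_L=2h\}$ if $r=2$. If it is a turn,
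the lead-in is therefore complete. We show that one of these possibilities always
occurs.

\emph{Case 1: $s_L\le d$.} Take $r=1$. The edge $E$ is not short at $h$, since
$|E|_{t_0}=s_L+s_R>h-t_0$. So we have a turn of type (i).

\emph{Case 2: $s_L>d$ and $n\le2$.} Then $r=1$ lands.

\emph{Case 3: $s_L>d$ and $n\ge3$.} Let $j\in\{0,1,2\}$ be the number of
neighbors of $E$ that are short at $c$. By \eqref{e:len},
\[
 w\equiv(\ell_L-c)+(\ell_R-c)+(n-2)(\ell_E-c).
\]
If $L$ is short and $L'$ is its other neighbor, then
$\ell_L-c=(\ell_{L'}-c)+(\ell_E-c)$, and similarly for $R$. Substituting, we get
\[
 w\equiv(\ell'-c)+(\ell''-c)+(n+j-2)(\ell_E-c),
\]
where $\ell'$ and $\ell''$ are nonnegative on $\De$. By Lemma~\ref{l:basic}(ii)
we can evaluate this at a point of $\De$ where $\ell_E\ge2c$. This gives
$w\ge(n+j-4)c$. If $n+j\ge5$, then $w\ge c>d$ and some $r$ lands. So assume that
$n+j\le4$.

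If $s_L>2d$, then $r=2$ lands. If $s_L<2d$, or if $s_L=2d$ and $L$ is not short
at $c$, then $r=2$ gives a turn of type (ii). It remains to treat $s_L=2d$ with
$L$ short at $c$. Then $j=1$, $n=3$, and $R$ is not short. If $s_R=2d$, we
interchange $L$ and $R$ and get a turn of type (ii). If $s_R>2d$, then $r=1$
lands.

Since there are finitely many layers, the construction ends at a turn.
\end{proof}

\section{Displaceability in toric manifolds}\label{s:disp}

\subsection{Lower bounds from potential functions}\label{ss:pot}

Let $\La_0$ be the ring of series $\sum a_jq^{\lambda_j}$ with $a_j\in\C$,
$\lambda_j\ge0$ and $\lambda_j\to\infty$. Its units $\La_0^\times$ are the series
with nonzero constant term, and each unit is an exponential. The point $u$ has
\emph{nonzero qW invariants} if, for some choice of $\alpha_F\in\La_0$, the
function
\[
 W_{u,\alpha}(\beta)=\sum_F\exp\bigl(\ip{\eta_F,\beta}+\alpha_F\bigr)\,
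 q^{\ell_F(u)},\qquad\beta\in\La_0^2,
\]
has a critical point. (For smooth compact $\De$, adding ghost facets does not
change this condition \cite[\S4.1]{ABM}.) We quote two results about closed
toric manifolds.

\begin{itemize}
\item[(F1)] If $u$ has nonzero qW invariants, then $L_u$ is nondisplaceable
\cite{FOOO2,W}; this is the formulation of \cite[Theorem 4.1.1]{ABM}.
\item[(F2)] Put $z_F=y^{\eta_F}q^{\ell_F(u)}$ for $y\in(\La_0^\times)^2$. The
Floer theoretic potential of $L_u$ has the form
\[
 \mathfrak{PO}^u=\sum_Fz_F+\sum_ja_jq^{\rho_j}\prod_Fz_F^{k_{jF}} .
\]
Here $a_j\in\C$ and $\rho_j>0$, for each $j$ the integers $k_{jF}\ge0$ are not
all zero, and only finitely many terms lie below any given order in $q$. If all
partial derivatives of $\mathfrak{PO}^u$ vanish modulo $q^\lambda$ at some $y$,
then $e(L_u)\ge\lambda$. See \cite[Theorems 4.6 and 5.11]{FOOO1}, and
\cite{FOOO3} for the underlying energy estimate.
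\end{itemize}

The next lemma is a form of the leading term equation of \cite{FOOO2}; compare
the tropical description by Kim--Lee \cite{KL}.

\begin{lem}\label{l:qW}
The qW invariants of $u$ vanish if and only if some edge is exposed at $u$.
\end{lem}

\begin{proof}
A critical point exists for some $\alpha$ exactly when there are units $b_F$
with $\sum b_Fq^{\ell_F(u)}\eta_F=0$. Suppose $F$ is exposed. Choose $v\in\R^2$
that pairs nontrivially with $\eta_F$, and trivially with all other $\eta_G$
having $\ell_G(u)\le\ell_F(u)$. Pairing the sum with $v$ leaves a single term of
lowest order, so the sum is nonzero.

Suppose no edge is exposed. Then for each $F$ there is a real relation
$\sum_Gr_{FG}\eta_G=0$ with $r_{FF}=1$, involving only edges with
$\ell_G(u)\le\ell_F(u)$. Put
\[
 b_G=\sum_F\theta_F\,r_{FG}\,q^{\ell_F(u)-\ell_G(u)}\in\La_0,
 \qquad\theta_F\in\C .
\]
Then $\sum b_Gq^{\ell_G(u)}\eta_G=0$. The constant term of $b_G$ is a linear form
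in $\theta$ in which $\theta_G$ has coefficient $1$. So all $b_G$ are units for
generic $\theta$.
\end{proof}

\begin{prop}\label{p:lower}
$e(L_u)\ge\fe(u)$ for all $u\in\Int\De$.
\end{prop}

\begin{proof}
If $\fe(u)=\infty$, apply Lemma~\ref{l:qW} and (F1). If $\fe(u)=\cH(u)$, apply
(F2), noting that $\mathfrak{PO}^u\equiv0$ modulo $q^{\cH(u)}$; see also
\cite[Proposition 3.2]{Br1}. In the remaining case, Lemma~\ref{l:values} shows
that $u$ lies on a segment $\De_m$, and that
$\ell_F(u)\ge\lambda:=\fe(u)>m$ for all $F\ne E,E^*$. Modulo $q^\lambda$, the
potential is then a Laurent polynomial in $\zeta=y^{\eta_E}$ alone, of the form
\[
 q^m\bigl(\zeta+\zeta^{-1}+\text{terms of positive order in }q\bigr).
\]
The critical point $\zeta=1$ of $\zeta+\zeta^{-1}$ is nondegenerate. By Hensel's
lemma it lifts to a critical point of this polynomial in $\La_0^\times$, and
(F2) applies.
\end{proof}

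\subsection{Closed four-manifolds}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that $\fe(u)<\infty$, and let $a=\cH(u)$. By Lemma~\ref{l:values} there
are three cases.

\emph{The point $u$ is interior to an edge of $\De_a$, with $a<m$.} By
Proposition~\ref{p:lead} and Theorem~\ref{t:turn}(ii), $e(L_u)\le a=\fe(u)$.

\emph{The point $u$ is a vertex of $\De_a$, with $a<m$, and is not a collapse
point.} The two edges $E,G$ through $u$ are adjacent in the layer with
$c_{i-1}<a\le c_i$, and both have positive length at height $a$. By
Lemma~\ref{l:turns}(i), $C=\{\ell_G=a\}$ is a turn. The segment $C\cap\De_a$ has
positive length and begins at $u$. Theorem~\ref{t:turn}(i) gives
$e(L_u)\le a=\fe(u)$.

\emph{The point $u$ lies on a segment $\De_m$, at a distance $\xi$ from a single
end that is less than half the length of $\De_m$.} The edge at that end has
$n_F=2$, so it is not short. By Lemma~\ref{l:turns}(i), the line containing
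$\De_m$, oriented away from that end, is a turn. Theorem~\ref{t:turn}(i) gives
$e(L_u)\le m+\xi=\fe(u)$.

With Proposition~\ref{p:lower} this proves that $e(L_u)=\fe(u)$ for all $u$, and
hence that (i) and (iii) are equivalent. Lemma~\ref{l:qW} gives the equivalence
of (ii) and (iii). The three cases above show that (iii) implies (iv), and (iv)
implies (i) by Lemma~\ref{l:probe} below.
\end{proof}

\subsection{Slices in higher dimensions}

A probe is a one-dimensional slice of a moment polytope. We can now use
two-dimensional slices in the same way.

\begin{cor}\label{c:slice}
Let $M$ be a closed toric manifold of any dimension, and let $V$ be a rational
affine plane through an interior point $u$ of its moment polytope $\Pi$. Suppose
that the subtorus annihilating the directions of $V$ acts freely on
$\Phi^{-1}(V)$. Then $e(L_u)\le\fe(u)$, where $\fe$ is computed in the smooth
polygon $\Pi\cap V$.
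\end{cor}

\begin{proof}
The reduced space is the toric four-manifold with polygon $\Pi\cap V$, and $L_u$
is the preimage of its fiber over $u$. A Hamiltonian displacing that fiber
lifts to one of the same Hofer norm displacing $L_u$; see \cite{AM} and
\cite[Lemma 3.1]{Br1}. Now apply Theorem~\ref{t:main}.
\end{proof}

\section{Proofs of results about turning probes}\label{s:proofs}

\subsection{Nodal trades, nodal slides and probes}

We use Symington's almost toric fibrations \cite{Sy,Ev}. The base of such a
fibration carries an integral affine structure away from finitely many nodes,
and each node has a straight \emph{eigenline} through it. All our bases are
identified with $\De$ as topological spaces, so $\cH$ keeps its meaning while
the affine structure changes. The following two operations produce a new almost
toric fibration of the same symplectic manifold
\cite[Proposition 6.2 and Theorem 6.5]{Sy}, \cite[\S\S8.2--8.3]{Ev}.

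\emph{Nodal slide.} Let $\sigma$ be an embedded arc of an eigenline that starts
at its node, lies in the interior of the base, and contains no other node. The
node can be moved to the other end of $\sigma$. The affine structure is
unchanged off $\sigma$. Suppose $(y_1,y_2)$ is an old integral affine chart at an
interior point of $\sigma$, with $\sigma=\{y_1=0\}$ and $y_2$ increasing in the
direction of motion. Then
\begin{equation}\label{e:slide}
 \bigl(y_1,\ y_2+\min(y_1,0)\bigr)
\end{equation}
is a new integral affine chart. Sliding back restores the old structure.

\emph{Nodal trade.} A vertex $F\cap G$ can be replaced by a node on its
\emph{bisector} $\{\ell_F=\ell_G\}$, with the bisector as eigenline. Along the
short arc $\sigma$ from the vertex to the node, the new charts are again given
by \eqref{e:slide}, and the boundary becomes straight.

Both operations are carried out over a small neighborhood of $\sigma$. In
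particular, the fiber over a given point $u\notin\sigma$ can be kept unchanged;
see the proof of \cite[Theorem 8.10]{Ev}, and \cite[Lemma 2.4]{BHS}. All arcs
used below avoid $u$, so the fiber over $u$ is always $L_u$.

A \emph{probe} in an almost toric base is an embedded straight segment that
avoids the nodes, starts on an edge of the base in an integrally transverse
direction, and otherwise lies in the interior. The following is McDuff's lemma
\cite[Lemma 2.4]{Mc}, in the form used in \cite[\S4]{BHS}.

\begin{lem}\label{l:probe}
If a point lies at distance $b$ from the start of a probe of length $l>2b$, then
its fiber has displacement energy at most $b$.
\end{lem}

\begin{proof}
A thin neighborhood of the probe, less its endpoint, contains a region that is
integral affine isomorphic to $[0,l)\times(-\delta,\delta)$. In action-angle
coordinates the preimage of this region is $D\times S^1\times(-\delta,\delta)$,
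where $D$ is an open disc of area $l$. The fiber is
$\Gamma\times S^1\times\{0\}$, where $\Gamma$ is a circle enclosing area $b$.
Since $l>2b$, compactly supported Hamiltonians on $D$ with Hofer norm arbitrarily
close to $b$ displace $\Gamma$. Multiply such a Hamiltonian by a cutoff function
of the last coordinate that equals $1$ near $0$.
\end{proof}

\subsection{Proving Theorem~\ref{t:turn}}

Let $c_{i-1}<h\le c_i$. Choose $h'\in(c_{i-1},h)$ so close to $h$ that
Definition~\ref{d:turn} applies on a neighborhood of $[h',h)$ in $(c_{i-1},h)$.
In case (ii), require also that $h'>\cH(u)$ and that the lead-in follows $C$
there. All changes will be made along arcs in $\{\cH\le h'\}$. So the interior of
the chord $C\cap\De_{h'}$ remains straight, and it is enough to continue its two
ends downward.

\subsubsection{Stage 1: straightening the height}

Trade all vertices for nodes, and slide the nodes upward along the bisectors.
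Apply \eqref{e:slide} with $(y_1,y_2)=(\ell_F-\ell_G,\ell_G)$. It shows that
$\cH=\min(\ell_F,\ell_G)$ becomes an integral affine coordinate along the part
of a bisector that a node has traversed.

Two nodes approach each collapse point $p$. Let $c$ be its height and $F$ the
collapsing edge. In the coordinates $x_1=\ell_{F_-}-c$, $x_2=\ell_{F_+}-c$ we
have, near $p$,
\[
 \cH-c=\min(x_1,\,x_2,\,x_1+x_2),
\]
and the nodes arrive along the two negative half-axes. Slide the node on the
$x_2$-axis through $p$ to the point $(0,\eps)$, and park it there. Near this
point $\cH-c=x_1$, so its eigenline is a level curve of $\cH$. Along its path
\[
 (y_1,y_2)=\bigl(x_1,\ x_2+\min(x_1,0)\bigr)
\]
is now an affine chart, and in this chart $\cH-c=\min(y_1,y_2)$. The eigenline of
the second node is $\{y_1=y_2\}$. Beyond $p$ this is the bisector
$\{\ell_{F_-}=\ell_{F_+}\}$ of the next layer. Slide the second node along it
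through $p$. As before, $\cH$ becomes affine behind the node.

Continue until the moving nodes reach the vertices of $\De_{h'}$. The arcs used
lie in the caustic or arbitrarily close to collapse points, and all lie in
$\{\cH\le h'\}$. We can therefore make them avoid $u$, and also the lead-in in
case (ii). The region $\{\cH<h'\}$ now has the following structure.
\begin{itemize}
\item Away from the nodes, $\cH$ is an integral affine coordinate. The boundary
$\{\cH=0\}$ is straight.
\item All nodes lie at critical heights, one for each edge deleted there. Their
eigenlines run along the level circles.
\item In the interior of the $k$th layer, let $t=\cH$ and let $y$ be the affine
arclength along $\partial\De_t$, measured from one bisector. Then $(y,t)$ are
integral affine coordinates, with $y$ defined modulo $P_k(t)$.
\end{itemize}
For the last statement, note that on both sides of the bisector between
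consecutive edges $F,G$, the function $y$ is $\ell_F-\ell_G$ plus an affine
function of $t$ with integral slope.

Call a straight line \emph{descending} if it has a primitive integral velocity
along which $\cH$ decreases at unit speed. Within a layer, the descending lines
are those of the form $y=y_0+nt$ with $n\in\Z$. Such a line crosses the whole
layer. It continues into the next one unless it runs into a node, and at
$\{\cH=0\}$ it is integrally transverse to the boundary.

Sliding parked nodes along their level circles preserves all the properties just
listed. We need two facts about such slides at a critical height $c$. In both,
$t<c$ is close to $c$, and the lines cross the level $c$ away from the nodes.

\begin{itemize}
\item[(S1)] If a node is slid across a descending line, then the continuation of
this line at height $t$ moves by $c-t$ along the level curve, in the direction in
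which the node moved.
\item[(S2)] Suppose that two descending lines cut out an arc of the level circle
containing $j$ nodes. If the gap between them on this side has length $\gamma(t)$
above height $c$, with $\gamma$ affine, then below it has length
$\gamma(t)-j(c-t)$.
\end{itemize}

For (S1), use an old chart $(\cH-c,y_2)$ as in \eqref{e:slide} in which the line
is $\{y_2=0\}$. Its new continuation is $\{y_2+\min(\cH-c,0)=0\}$, that is,
$y_2=c-t$. Statement (S2) is clear if $j=0$, since the closed arc then lies in
one affine chart. In general, slide the $j$ nodes out across one end of the arc.
By (S1), each of them increases the gap below by $c-t$, and afterwards we are in
the case $j=0$.

\subsubsection{Stage 2: the first leg}

By Definition~\ref{d:turn}(a), the line $C$ enters $\De_{h'}$ at a point near
which the affine structure has not been changed. Its backward continuation is a
descending line $\lambda_1$. We extend $\lambda_1$ to the boundary, treating the
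critical heights from the top down.

In case (ii), suppose that $\lambda_1$ has followed the lead-in down to a
critical height $c>\cH(u)$. Its continuation and the next segment of the lead-in
are descending lines starting at the same point. So they differ by $n(c-t)$ for
some $n\in\Z$. There is at least one node on this level circle. Move the nodes
around the circle, keeping their cyclic order, until the signed number of
passages across $\lambda_1$ is $n$. By (S1), $\lambda_1$ now follows the next
segment. In this way $\lambda_1$ reaches $u$.

At every other critical height, and at all critical heights in case (i), we just
continue $\lambda_1$, first sliding a node slightly if it is in the way. No slide
is needed at the height of $u$, since $u$ is not a node. We obtain a descending
line from height $h'$ to the boundary that avoids the nodes, and that passes
through $u$ in case (ii).

\subsubsection{Stage 3: the second leg}

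If $C$ leaves $\De_{h'}$ at an interior point of an edge, its continuation is a
descending line $\lambda_2$, by Definition~\ref{d:turn}(b). If it leaves at a
vertex, then (b) says that it runs along the bisector. In that case let
$\lambda_2$ be the descending line that starts along this bisector. It is the
eigenline of the node sitting at the vertex.

We extend $\lambda_2$ downward and maintain the following condition:
\begin{equation}\label{e:gap}
 \parbox{0.8\textwidth}{In the current layer, the two gaps between $\lambda_1$
 and $\lambda_2$ have lengths given by affine functions $\gamma_1,\gamma_2$.
 These are positive at the height where the legs start in this layer, and at
 $t=0$.}
\end{equation}
Just below $h'$ this is Definition~\ref{d:turn}(c). Condition \eqref{e:gap}
implies that both gaps are positive down to the bottom of the layer, so the legs
do not meet there.

Suppose the legs arrive at a critical height $c=c_k$, which carries $J$ nodes.
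The sum of the gaps is the length of the level circle. So by
Lemma~\ref{l:layers}(iv),
\[
 \gamma_1(0)+\gamma_2(0)=P_{k+1}(0)=P_k(0)+Jc>(J+1)c .
\]
The integers $\lceil\gamma_1(0)/c\rceil-1$ and $\lceil\gamma_2(0)/c\rceil-1$ are
nonnegative. Their sum exceeds $J-1$, and so is at least $J$. Hence there are
integers $j_1,j_2\ge0$ with
\[
 j_1+j_2=J,\qquad j_1c<\gamma_1(0),\qquad j_2c<\gamma_2(0).
\]
The complement of $\lambda_1$ in the level circle is an open interval, which
$\lambda_2$ divides into the two gaps. Slide the nodes within this interval until
$j_1$ of them lie in the first gap and $j_2$ in the second. These slides avoid
$\lambda_1$ and $u$, and they leave the affine structure above height $c$
unchanged. By (S2), the gaps in the next layer are
\[
 \gamma_1(t)-j_1(c-t)\qquad\text{and}\qquad\gamma_2(t)-j_2(c-t).
\]
Both are positive at $t=c$ and at $t=0$, so \eqref{e:gap} persists. By induction
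$\lambda_2$ reaches the boundary, avoiding $\lambda_1$ and the parked nodes.

If $\lambda_2$ started at a node, we now slide that node down $\lambda_2$ to
height $\eps/2$. This restores the original affine structure near the exit
vertex, so the chord continues straight into $\lambda_2$. The change of chart
\eqref{e:slide} is the identity on the sliding arc, so $\lambda_2$ remains
straight and keeps its affine length.

\subsubsection{Conclusion}

Follow $\lambda_1$ up from the boundary, then the chord $C\cap\De_{h'}$, and then
$\lambda_2$ down to height $\eps$. This is a probe. If $w$ denotes the length of
$C\cap\De_h$, then the probe has length
\[
 h'+\bigl(2(h-h')+w\bigr)+(h'-\eps)=2h+w-\eps .
\]
In case (i), $u$ lies on it at distance $h+\xi<h+w/2$ from the start. In case
(ii), $u$ lies on it at distance $\cH(u)<h$. For small $\eps$, the point $u$ is
less than halfway along in both cases, and Lemma~\ref{l:probe} completes the
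proof. \qed

\subsection{Proving Theorem~\ref{t:res}}\label{ss:res}

The moment polygon of a minimal resolution is smooth. It has two nonparallel
unbounded edges, and each compact edge has self-intersection at most $-2$, that
is, $n_F\le0$; see \cite[\S4.3]{ABM}. So no edge ever collapses, and there is a
single layer $0\le t<\infty$. Stage 1 can be carried out up to any height $h'$,
and it parks no nodes. In the coordinates $(y,t)$, the region $\{\cH<h'\}$
becomes the standard strip $\R\times[0,h')$. Let $a=\cH(u)$.

Suppose $u$ is an interior point of an edge of $\De_a$. As in \cite{Sch}, take
$h'>2a$. The line $\{y=\text{const}\}$ through $u$ is a probe of length greater
than $2a$, on which $u$ lies at distance $a$ from the start.

Suppose $u$ is the vertex $E\cap G$ of $\De_a$. Take $h'<a$ close to $a$, and let
$C=\{\ell_G=a\}$, oriented so that $\ell_E$ increases. The backward continuation
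of $C$ is a descending line in the strip, and it reaches the boundary at distance
$a$ from $u$. If $G$ is unbounded, we obtain a probe of infinite length.
Otherwise, as in Lemma~\ref{l:turns}(i), the forward continuation of $C$ is a
second descending line. At height $t$ the two lines are separated by
$|G|_t+2(a-t)>0$, so they are disjoint. We obtain probes of every length less
than $2a+|G|_a$.

In each case Lemma~\ref{l:probe} gives $e(L_u)\le a$. \qed

\end{document}
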